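\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathcal G}
\newcommand{\Or}{\mathcal O}
\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\jl}{\langle\lambda\rangle}
\newcommand{\vv}{\textsc{v}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sech}{\operatorname{sech}}

\title{Instability forces radiation for the cubic NLS on metric graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We study the focusing cubic Schr\"odinger equation on a noncompact metric graph with delta interactions at the vertices. On a star graph it is known which standing waves are stable, but not what happens to a solution once it has left an unstable one.

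\noindent
We prove that it never comes back: it sends a fixed amount of mass to infinity at a fixed positive speed. This one-pass theorem holds for every standing wave of a star graph, at every mass and every nonzero coupling, and on general graphs under two conditions on the linearization. As a consequence, we describe the dynamics on a star graph up to and slightly above the first excited energy. An open set of solutions enters the potential well of the symmetric state and stays there forever.

\noindent
The proof rests on a rigidity theorem: two solutions that do not radiate cannot approach each other exponentially. It uses integrability on one halfline at a time, and needs neither a virial identity nor a Fermi golden rule.
\end{abstract}

\section{Introduction}

The nonlinear Schr\"odinger equation (NLS) on a metric graph models nonlinear waves in branched structures, such as networks of optical waveguides or traps for Bose--Einstein condensates (see \cite{noja}). Its standing waves have been studied in depth. Much less is known about large solutions that do not remain near a stable standing wave. The available results typically cover a finite time interval \cite{acfn-rmp,hz}, or rely on an energy barrier that the solution cannot cross \cite{cn}.

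In this paper we consider the cubic equation
\begin{equation}\label{nls}
i\partial_t u = Hu-2|u|^2u
\end{equation}
on a graph $\G$ with finitely many edges, at least one of which is a halfline. Here $H=-\Delta+V$ has delta interactions at the vertices, and $V$ vanishes on the halflines (see Section \ref{sec:setting}). The basic example is the star graph with $N$ halflines, $V=0$, and an interaction of strength $-\alpha$ at the vertex $\vv$.

For $N\ge3$ and $\alpha>0$, Adami, Cacciapuoti, Finco and Noja \cite{acfn-local} proved that the symmetric bound state $\Psi_\omega$ is a local minimizer of the energy at every mass. It is therefore orbitally stable, even when there is no ground state. They expected the other bound states to be saddle points. This was confirmed by Kairzhan \cite{kairzhan}, who showed that all of them are unstable (see also \cite{ag}).

The energy landscape thus consists of a well around $\Psi_\omega$, an exterior region containing the solitons that run away along the edges, and saddles in between. Does a solution that leaves a saddle come back to it? Can a solution that enters the well from outside be trapped there? Finite-dimensional Hamiltonian models, like those of \cite{ghw,mw}, suggest a recurrent motion: they have homoclinic loops, and in a well of finite volume Poincar\'e recurrence makes permanent capture an event of measure zero. We prove that the NLS behaves in the opposite way.

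Let $\Or_\Phi=\{e^{i\theta}\Phi:\theta\in\R\}$, let $\dist$ be the distance in $H^1(\G)$, and let
$$Q_L(u)=\sum_{e\ {\rm halfline}}\int_L^\infty|u_e|^2\,dx .$$
We call a bound state \emph{admissible} if it is positive and nondegenerate, and none of its unstable modes vanishes on all the halflines (Definition \ref{admissible}). On a star graph with $\alpha\ne0$, every bound state is admissible up to a phase. Our main result is the following.

\medskip\noindent
{\bf Theorem 1.} {\em Let $\Phi$ be an admissible bound state and let $\delta>0$. There exist $\ve,m,v,T>0$ such that, if a solution of \eqref{nls} satisfies
$$\dist(u(t_1),\Or_\Phi)\le\ve,\qquad \dist(u(t_2),\Or_\Phi)\ge\delta$$
for some $t_1<t_2$, then
\begin{equation}\label{radiation}
Q_{v(t-t_2)}(u(t))\ge m\qquad\text{for all }t\ge t_2+T .
\end{equation}

\noindent
Moreover (one-pass property), for every bound state $\Phi^+$, possibly $\Phi$ itself, there is $\ve'>0$ such that the following holds. If $t_1<t_3$, $\dist(u(t_1),\Or_\Phi)\le\ve'$ and $\dist(u(t_3),\Or_{\Phi^+})\le\ve'$, then $\dist(u(t),\Or_\Phi)<\delta$ for all $t\in[t_1,t_3]$.}

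\medskip
No smallness, symmetry or genericity is assumed, and the number of unstable or internal modes is arbitrary. In particular, on a star graph with $\alpha\neq0$ there are no homoclinic or heteroclinic orbits between standing waves. The theorem also covers every positive nondegenerate bound state on the line with a compactly supported potential, for instance a double well.

Theorem 1 allows us to describe the dynamics around the well of $\Psi_\omega$. Consider the star graph with $N\ge3$ and $\alpha>0$, and set
\begin{equation}\label{constants}
\beta=\frac{\alpha}{N-2},\qquad \kappa=\frac{M+\alpha}{N},\qquad m_*=\kappa+\beta,\qquad E_*=\frac{\alpha\beta^2-N\kappa^3}{3}.
\end{equation}
Excited states of mass $M$ exist precisely when $M>2\beta$. The lowest ones have energy $E_*$ and a single bump, lying on an edge of mass $m_*$. They form a set $\mathcal S$ of $N$ circles. Let $H^1_M$ be the set of functions of mass $M$ in $H^1(\G)$, and let $m_j(u)$ be the mass on the $j$-th edge. We define the \emph{well} and its \emph{exterior} by
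$$\mathcal W=\{u\in H^1_M:\max_j m_j(u)<m_*\},\qquad \mathcal X=\{u\in H^1_M:\max_j m_j(u)>m_*\}.$$
The well contains the symmetric state. The exterior contains the solitons of mass $M$ located far from the vertex.

\medskip\noindent
{\bf Theorem 2.} {\em Let $N\ge3$, $\alpha>0$ and $M>2\beta$.
\begin{enumerate}
\item A solution in $H^1_M$ with energy below $E_*$ stays in $\mathcal W$ for all times, or in $\mathcal X$ for all times.
\item For every $\delta>0$ there is $\ve>0$ with the following property. To every solution in $H^1_M$ with energy below $E_*+\ve$ there corresponds a single closed interval $I$, possibly empty or unbounded, such that $\dist(u(t),\mathcal S)\le\delta$ on $I$, and on each component of $\R\setminus I$ the solution stays in $\mathcal W$ or stays in $\mathcal X$. Whenever it is in $\mathcal W$, one has $|u(t,\vv)|\ge a_0$, with $a_0=a_0(N,\alpha,M)>0$.
\item (Capture.) For every $\ve>0$ there is a nonempty open subset of $H^1_M$, made of data with energy below $E_*+\ve$, whose solutions lie in $\mathcal X$ for all sufficiently negative times and in $\mathcal W$ for all sufficiently large times.
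\end{enumerate}}

Hence the local minimum found in \cite{acfn-local} traps solutions that arrive from outside, although they have enough energy to leave again. By time reversal, item 3 also shows that the level $E_*$ in item 1 is sharp.

Both theorems come from a rigidity property that is not specific to standing waves. We say that a solution $\varphi$ is \emph{confined} if $Q_{v|t|}(\varphi(t))\to0$ as $t\to\pm\infty$, for every $v>0$. Every solution whose trajectory is precompact in $L^2(\G)$ is confined.

\medskip\noindent
{\bf Theorem 3.} {\em Let $u$ and $\varphi$ be solutions of \eqref{nls}, with $\varphi$ confined. Suppose that on some halfline $e$
$$\|u_e(t)-\varphi_e(t)\|_{H^1(\R^+)}\le Ce^{\sigma t}\qquad\text{for }t\le0,$$
where $\sigma>0$. Then either $u_e=\varphi_e$ at all times, or there is $v>0$ such that
$$\liminf_{t\to+\infty}\int_{vt}^\infty|u_e(t,x)|^2dx>0 .$$}

On a star graph, therefore, two distinct precompact trajectories never approach each other exponentially. In particular, no periodic or quasi-periodic solution has a homoclinic orbit with exponential convergence, which is the usual source of chaos in Hamiltonian systems.

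One-pass theorems were introduced by Nakanishi and Schlag \cite{ns}, and one was proved by Nakanishi \cite{nakanishi} for small mass excited states of the three-dimensional NLS with a potential. Those problems are mass-supercritical, and a virial identity with a definite sign prevents the return. We know of no such identity here. To our knowledge, Theorem 1 is the first one-pass theorem for the mass-subcritical NLS on a graph or with a potential. Our analysis near the saddle is the standard one of \cite{dm,ns}. The new ingredient is Theorem 3, together with its uniform version, Proposition \ref{rigidity}.

The idea is best seen for the linear equation on a halfline. If a solution does not radiate, the time Fourier transform of its boundary value is supported in a halfline. By the classical uniqueness theorem for Hardy spaces, such a function cannot decay exponentially as $t\to-\infty$ unless it vanishes. We prove a nonlinear version of this fact by means of the Zakharov--Shabat Lax pair \cite{zs}, using its time part at the endpoint of the halfline as in \cite{fis}. The vertex conditions play no role. This matters because the equation on the whole graph is known to be integrable only in special situations, such as that of symmetric data \cite{dp}. The strategy of classifying the solutions that do not radiate is borrowed from \cite{kk,dkm}. The passage from vanishing radiation to analytic continuation is in the spirit of Remling's theorem \cite{remling}.

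The method is limited to the cubic power, and the constants in Theorem 1 are not explicit. The mass in \eqref{radiation} may be carried by dispersive waves or by solitons. We do not prove soliton resolution. In particular, we do not show that a captured solution converges to a standing wave, or that its soliton came from infinity.

The paper is organized as follows. Section \ref{sec:setting} fixes the notation and collects known facts. Section \ref{sec:halfline} deals with a single halfline and proves Theorem 3. Theorem 1 is proved in Section \ref{sec:ejection}, and Theorem 2 in Section \ref{sec:well}.

\section{Setting, notation, previous results}\label{sec:setting}

The graph $\G$ is connected, and each halfline is identified with $\R^+=[0,\infty)$. Functions in $H^1(\G)$ are continuous at the vertices. The operator $H$ acts as $-u''+Vu$, where $V$ is real, bounded, and zero on the halflines. Its domain $D(H)$ consists of the functions in $H^1(\G)$ that are $H^2$ on each edge and whose outgoing derivatives at each vertex $\vv$ add up to $-\alpha_\vv u(\vv)$, with $\alpha_\vv\in\R$. Any bounded compactly supported potential fits this scheme after inserting vertices of degree two. Mass and energy are
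$$Q(u)=\int_\G|u|^2,\qquad E(u)=\int_\G\big(|u'|^2+V|u|^2-|u|^4\big)-\sum_\vv\alpha_\vv|u(\vv)|^2 .$$
The cubic equation of \cite{acfn-local} is obtained by multiplying $u$ by $\sqrt2$. We write $\langle\cdot,\cdot\rangle$ for the real scalar product of $L^2(\G)$. We shall use the following facts.

\smallskip
1. Equation \eqref{nls} is globally well posed in $H^1(\G)$, and it conserves $Q$ and $E$, which bound the $H^1$ norm \cite{acfn-jde,cfn}. Data in $D(H)$ give solutions in $C(\R;D(H))\cap C^1(\R;L^2)$, by the usual argument of differentiating in time \cite{cazenave}. Such solutions approximate every solution in $H^1$, uniformly on bounded time intervals.

\smallskip
2. A \emph{bound state} is a nonzero solution $\Phi\in D(H)$ of $H\Phi+\omega\Phi=2|\Phi|^2\Phi$. It gives the standing wave $e^{i\omega t}\Phi$. If $\Phi>0$, then $\omega>0$, and we set
$$L_+=H+\omega-6\Phi^2,\qquad L_-=H+\omega-2\Phi^2 .$$
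Being positive, $\Phi$ is the ground state of $L_-$. Hence $L_-$ is coercive in $H^1$ on $\Phi^\perp$.

\begin{definition}\label{admissible}
A positive bound state $\Phi$ is \emph{admissible} if
\begin{itemize}
\item[(A1)] the only $f\perp\Phi$ with $L_+f\in\R\Phi$ is $f=0$;
\item[(A2)] no nonzero solution $(f,g)$ of $L_-g=f$, $L_+f=-\nu^2g$, with $\nu>0$, vanishes on all the halflines.
\end{itemize}
\end{definition}

Condition (A2) is trivial on a star graph. On the line with a potential it follows from uniqueness for ordinary differential equations.

\smallskip
3. On a star graph with $\alpha\ne0$ and $V=0$, the bound states were classified in \cite{acfn-jde}. Up to a phase they are
$$\Phi_j(x)=\kappa\sech(\kappa(x+x_j)),\qquad \omega=\kappa^2,$$
where the numbers $r_j=-\kappa\tanh(\kappa x_j)$ have the same modulus and add up to $-\alpha$. The $j$-th edge carries the mass $\kappa+r_j$, and it has a \emph{bump} if $r_j>0$. The total mass is $M=N\kappa-\alpha$. The state $\Psi_\omega$ has $r_j=-\alpha/N$. The states in $\mathcal S$ have $r_j=\beta$ on one edge and $r_j=-\beta$ on the others.

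Kairzhan \cite[Theorem 3.1]{kairzhan} proved that $\ker L_+=\{0\}$ for all these states. He also proved that, when the interaction is attractive, $L_+$ has $k+1$ negative eigenvalues at a state with $k$ bumps. Now $L_+\partial_\omega\Phi=-\Phi$ and $2\langle\Phi,\partial_\omega\Phi\rangle=dM/d\omega>0$. Hence (A1) holds, and for $\Phi\in\mathcal S$ the form of $L_+$ on $\Phi^\perp$ has exactly one negative direction.

\smallskip
4. On a halfline the equation reads $iu_t+u_{xx}+2|u|^2u=0$. It is equivalent to $A_t-B_x+[A,B]=0$, where $\la\in\mathbb C$ and
$$A=\begin{pmatrix}-\la/2&u\\-\bar u&\la/2\end{pmatrix},\qquad
B=i\begin{pmatrix}\la^2/2+|u|^2&u_x-\la u\\ \bar u_x+\la\bar u&-\la^2/2-|u|^2\end{pmatrix}.$$
Both matrices are traceless, and they are skew-Hermitian for $\la\in i\R$. The systems $Y_x=AY$ and $Y_t=BY$ are invariant under $Y\mapsto Y^\#$, where
$$Y^\#(\la)=\begin{pmatrix}0&-1\\1&0\end{pmatrix}\overline{Y(-\bar\la)} .$$

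\section{Solutions that do not radiate}\label{sec:halfline}

Fix $K\ge1$. In this section a \emph{regular solution} is a function in $C(I;H^2(\R^+))\cap C^1(I;L^2(\R^+))$ that solves the cubic NLS on the halfline and satisfies $\|u(t)\|_{H^1}\le K$. No condition is imposed at $x=0$. Constants $C$ do not depend on the solution or on the interval $I$. We put
$$\jl=1+|\la|,\qquad \gamma=\gamma(\la)=\im\la^2,\qquad \rho=\rho(\la)=\min\{1,|\re\la|,|\im\la|\}.$$

For $u\in L^2(\R^+)$ and $\re\la>0$, the \emph{Jost vector} $J=(a,b)^T$ is defined by
\begin{equation}\label{jost}
a(x)=1-\int_x^\infty ub\,dy,\qquad b(x)=\int_x^\infty e^{-\la(y-x)}\bar u\,a\,dy .
\end{equation}
Thus $e^{-\la x/2}J$ solves $Y_x=AY$, and $J\to e_1=(1,0)^T$ as $x\to\infty$. When $x$ is not indicated, $J$ is evaluated at $x=0$.

\begin{lemma}\label{l:jost}
Let $m=\|u\|_{L^2}^2\le K^2$.
\begin{itemize}
\item[(a)] $J$ is holomorphic in $\re\la>0$, with $|J|\le1$ and $|1-a|\le m/\re\la$. For fixed $\la$, it is a smooth and Lipschitz function of $u$. If $\|u\|_{H^1}\le K$, then $|\la b-\overline{u(0)}|\le C\la^{-1/2}$ for real $\la\ge1$.
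\item[(b)] The boundary values satisfy $\|J-e_1\|^2_{L^2(i\R)}\le2\pi m$.
\item[(c)] Let $0<2r\le\re\la_0$ and $p=r/(8K^2)$. Then the mean value of $|J|^{-2p}$ over the disc $|\la-\la_0|<r$ is at most $3e$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Eliminating $b$ from \eqref{jost} gives a Volterra equation for $a$, whose kernel is dominated by a function of $L^1$ norm at most $m/\re\la$. The Neumann series gives existence, holomorphy and the dependence on $u$. Next,
\begin{equation}\label{monotone}
\partial_x|J|^2=2\re\la\,|b|^2 ,
\end{equation}
so $|J|\le1$. Young's inequality gives $\|b\|_{L^2}\le\sqrt m/\re\la$, whence the bound on $1-a$. The last claim follows from the formula for $b$ and from $|u(y)-u(0)|\le K\sqrt y$.

(b) The harmonic function $\re(1-a)$ is nonnegative, and it is at most $m/\la$ for $\la>0$. By the Herglotz representation, its integral over any vertical line is at most $\pi m$. Since $|J|\le 1$, we have $|J-e_1|^2\le2\re(1-a)$, and Fatou's lemma concludes.

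(c) The canonical factorization of the bounded function $a$ (see \cite{garnett}) gives
$$-\log|a(\la)|=c\,\re\la+\int_{\re\zeta\ge0}g(\la,\zeta)\,d\mu(\zeta),\qquad
g(\la,\zeta)=\frac1{2\re\zeta}\log\Big|\frac{\la+\bar\zeta}{\la-\zeta}\Big| .$$
Here $c\ge0$, $\mu\ge0$, and $g=\re\la/|\la-\zeta|^2$ when $\re\zeta=0$. As $\la\to+\infty$ we have $\la g\to1$. Hence (a) and Fatou's lemma give $c=0$ and a total mass $|\mu|\le m$.

One always has $g\le\re\la/|\la-\zeta|^2$. If $|\la-\zeta|<\re\la/2$, one also has $g\le(\re\la)^{-1}\log(5\re\la/(2|\la-\zeta|))$. Since $s\mapsto s^{-1}(1+\log^+(s/|\la-\zeta|))$ is nonincreasing, it follows that
$$g(\la,\zeta)\le\frac4r\Big(1+\log^+\frac r{|\la-\zeta|}\Big)\qquad\text{for }\re\la\ge r .$$
We may assume $\mu\neq0$. By Jensen's inequality, on the disc
$$|J|^{-2p}\le|a|^{-2p}\le e\int\Big(1+\frac r{|\la-\zeta|}\Big)\frac{d\mu(\zeta)}{|\mu|}.$$
The mean value of $r/|\la-\zeta|$ over the disc is at most $2$.
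\end{proof}

Given a regular solution, let $U(t,s)=U(t,s;\la)$ be the propagator of $Y_t=BY$ at $x=0$. It is entire in $\la$, has determinant one, and is unitary for $\la\in i\R$. Let $J(t)$ be the Jost vector of $u(t)$. Then
\begin{equation}\label{evolution}
U(t,s)J(s)=e^{i\la^2(t-s)/2}J(t),\qquad U(t,s)J^\#(s)=e^{-i\la^2(t-s)/2}J^\#(t),
\end{equation}
for $\re\la>0$ and $\re\la<0$ respectively, and almost everywhere on $i\R$. Indeed, by the Lax equation, $J_t-(B-i\la^2/2)J$ solves the same equation in $x$ as $J$. It tends to zero at infinity, so it vanishes by \eqref{monotone}.

\begin{lemma}\label{l:short}
If $|t-s|\le\jl^{-2}$, then $\|U(t,s)\|\le C$. If $\tilde U$ is the propagator of a second regular solution $\tilde u$, then
$$\|U(t,s)-\tilde U(t,s)\|\le C\sup_{\tau\in[s,t]}\|u(\tau)-\tilde u(\tau)\|_{H^1}.$$
\end{lemma}

\begin{proof}
Call $\ve$ the supremum, which we may assume positive. By averaging in $x$ and the Cauchy--Schwarz inequality, there is $x_0\in(0,\jl^{-1})$ such that
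$$\Big|\int_s^t\Big(\frac{|u_x|}K+\frac{|u_x-\tilde u_x|}\ve\Big)(\tau,x_0)\,d\tau\Big|\le2 .$$
At $x=x_0$, the matrices $B$ and $B-\tilde B$ therefore have $L^1$ norms in time bounded by $C$ and $C\ve$. The same bounds hold for $A$ and $A-\tilde A$ in $L^1(0,x_0)$, at each time. By the Lax equation, $U(t,s)$ is obtained by propagating from $0$ to $x_0$ at time $s$, then from $s$ to $t$ at $x_0$, and then back to $0$. Gronwall's lemma applied to the three factors gives both estimates.
\end{proof}

The next lemma gives bounds that are uniform in time. The difficulty is that $|J|$ has no pointwise lower bound, since solitons may travel far from the origin. Lemma \ref{l:jost}(c) takes its place.

\begin{lemma}\label{l:long}
(a) Let $\re\la_0<0$ and $\gamma(\la_0)(s-t)>0$. Let $Y(\la)$ be a holomorphic vector on the disc $D=\{|\la-\la_0|<\rho(\la_0)/2\}$ such that
$$|\det(Y,J^\#(s))|\le1,\qquad |Y|\le e^{\gamma(s-t)}\qquad\text{on }D .$$
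Then $G=e^{i\la^2(s-t)/2}U(t,s)Y$ satisfies, at $\la=\la_0$,
\begin{equation}\label{Gbound}
|G|\le e^{C\jl/\rho^2},\qquad\text{and}\qquad |G|\le C\Big(1+\frac{\jl^2}{|\gamma|}\Big)\quad\text{if }\re\la\le-2K^2 .
\end{equation}
(b) For every $\gamma_0>0$ and all $t,s$,
$$\|U(t,s;\la)\|\le C(\gamma_0)\,e^{|\la|^4+\gamma_0|t-s|/2}\qquad\text{if }|\gamma(\la)|\le\gamma_0 .$$
\end{lemma}

\begin{proof}
(a) Let $h_0=(2+|\la_0|)^{-2}$ and $n=\lceil|s-t|/h_0\rceil$. Put $h=(s-t)/n$ and $t_k=t+kh$. Then $0<\gamma h\le1$ on $D$, and either $n=1$ or $|h|\ge h_0/2$. Set $J_k^\#=J^\#(t_k)$ and $G_k=e^{i\la^2(s-t_k)/2}U(t_k,s)Y$. By \eqref{evolution}, $\det(G_k,J^\#_k)$ does not depend on $k$. So in the orthogonal decomposition $G_k=c_kJ_k^\#+G_k^\perp$ we have $|G_k^\perp|\le1/|J_k^\#|$.

The matrix $e^{i\la^2h/2}U(t_{k-1},t_k)$ is bounded by Lemma \ref{l:short}. It maps $G_k$ to $G_{k-1}$, and $J^\#_k$ to $e^{i\la^2h}J^\#_{k-1}$. Hence
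$$|c_{k-1}|\le e^{-\gamma h}|c_k|+\frac C{|J_k^\#|\,|J_{k-1}^\#|},\qquad |c_n|\le\frac{e^{\gamma nh}}{|J_n^\#|}.$$
Iterating and using $|J_k^\#|\le1$, we obtain on $D$
\begin{equation}\label{sum}
|G|\le C|J_n^\#|^{-2}+C\sum_{k=0}^ne^{-k\gamma h}|J_k^\#|^{-2}.
\end{equation}
If $\re\la\le-2K^2$, then $|J_k^\#|\ge1/2$, and the second bound in \eqref{Gbound} follows.

For the first bound, write $\rho=\rho(\la_0)$ and let $p=\rho/(16K^2)<1$. Raise \eqref{sum} to the power $p$, using subadditivity, and average over $D$. The function $|G|^p$ is subharmonic, and $|\gamma|\ge\rho^2/2$ on $D$. Lemma \ref{l:jost}(c) then gives
$$|G(\la_0)|^p\le C+C\sum_{k=0}^n e^{-kp\rho^2|h|/2}\le C\langle\la_0\rangle^2\rho^{-3}.$$
Taking logarithms proves the claim.

(b) Apply (a) to constant unit vectors. Since $\|U(t,s)\|=\|U(s,t)\|$, and by the symmetry $\#$, we get $\|U(t,s)\|\le Ce^{C\jl/\rho^2+|\gamma||t-s|/2}$ for all $\la$ off the axes. On the curves $|\gamma|=\gamma_0$ one has $1/\rho\le C\jl$. In the region $|\gamma|\le\gamma_0$ one has $\re\la^4\ge|\la|^4-2\gamma_0^2$. Thus $\|e^{-\la^4}U(t,s)\|\le Ce^{\gamma_0|t-s|/2}$ on the boundary of this region. For fixed $t$ and $s$, this function tends to zero at infinity in the region, because $U(t,s)$ has order at most two by Lemma \ref{l:short}. The maximum principle concludes.
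\end{proof}

We now show that, in the absence of radiation, the Jost vector continues through the imaginary axis. Let $\Diamond$ be the open rhombus with vertices $i$, $2i$ and $\frac32i\pm\frac18$. Let $\mathcal D_+$ be the union of $\Diamond$ and the two open upper quadrants, and let $\mathcal D_-=-\mathcal D_+$.

\begin{lemma}\label{l:continuation}
Let $u_n$ be regular solutions on $[S_n,T_n]$, with $S_n<0<T_n$. Suppose that, for some sequence $v_n\to0^+$,
\begin{equation}\label{norad}
\|u_n(s)\|_{L^2(v_n|s|,\infty)}\to0\qquad\text{for }s=S_n\text{ and for }s=T_n .
\end{equation}
Then, along a subsequence, the Jost vectors of $u_n(0)$ converge in $\re\la>0$ to a function $J$ that continues holomorphically to $\mathcal D_+$ and to $\mathcal D_-$. On these sets the matrix $Z=(J,J^\#)$ has determinant one. It satisfies $\|Z\|\le e^{C\jl/\rho^2}$ off the axes, and it is bounded at infinity on every ray from the origin not contained in an axis.
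\end{lemma}

\begin{proof}
Denote by $J_n(t)$ and $U_n$ the Jost vector and the propagator of $u_n$. The convergence of $J_n(0)$ along a subsequence follows from Montel's theorem. We treat $\mathcal D_+$, using $s=S_n$. The case of $\mathcal D_-$ is identical, with $s=T_n$.

Let $L=v_n|s|$, and let $Y_n$ be the Jost vector of $u_n(s)\mathbf 1_{[0,L]}$. It is entire, and \eqref{monotone} gives $|Y_n|\le e^{L|\re\la|}$. Let $\hat J_n=(\hat a_n,\hat b_n)^T$ be the Jost vector of the tail $u_n(s,L+\cdot)$. The two potentials $u_n(s)$ and $u_n(s)\mathbf 1_{[0,L]}$ agree on $[0,L]$, so we can compare their Jost vectors at $x=L$. This yields
\begin{gather*}
\det(Y_n,J_n^\#(s))=\overline{\hat a_n(-\bar\la)}\qquad(\re\la<0),\\
|Y_n-J_n(s)|=|e_1-\hat J_n|\qquad(\la\in i\R).
\end{gather*}
Define the entire function $G_n=e^{i\la^2s/2}U_n(0,s)Y_n$. By \eqref{evolution}, unitarity, Lemma \ref{l:jost} and \eqref{norad},
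\begin{equation}\label{jump}
\|G_n-J_n(0)\|_{L^2(i\R)}\to0,\qquad \det(G_n,J_n^\#(0))\to1\quad(\re\la<0).
\end{equation}
In the second quadrant, $\gamma s=2|\re\la|\,|\im\la|\,|s|$. So Lemma \ref{l:long}(a) applies, and $G_n$ satisfies \eqref{Gbound} wherever $\im\la\ge v_n$. Along a subsequence, $G_n$ converges in that quadrant to a holomorphic function $G$ satisfying \eqref{Gbound}.

It remains to show that $G$ continues $J$. Let
$$\chi(\la)=\exp\big(R(\la-i)^{-2}+R(\la-2i)^{-2}\big).$$
The sides of $\Diamond$ make angles smaller than $\pi/8$ with the imaginary axis. Therefore, in $\Diamond$,
$$|\chi|\le\exp\Big(-\tfrac R2|\la-i|^{-2}-\tfrac R2|\la-2i|^{-2}\Big).$$
Put $F_n=\chi G_n$ on the left half of $\Diamond$ and $F_n=\chi J_n(0)$ on the right half. On $\partial\Diamond$, $\rho$ is comparable to the distance from $\{i,2i\}$. Hence, for $R$ large, $F_n$ is bounded on $\partial\Diamond$ uniformly in $n$.

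Add Cauchy's formulas for the two halves. They express $F_n$, in either half, as its Cauchy integral over $\partial\Diamond$ plus the Cauchy integral of its jump over $[i,2i]$. The second term tends to zero by \eqref{jump}. The first is holomorphic in $\Diamond$ and locally bounded, uniformly in $n$. So $\lim F_n$ extends holomorphically to $\Diamond$, and $G$ continues $J$.

The statements about $Z$ follow from \eqref{Gbound}, \eqref{jump} and $|J|\le1$ in $\re\la>0$.
\end{proof}

\begin{proposition}\label{rigidity}
Let $u_n$ and $\tilde u_n$ be regular solutions on $[S_n,T_n]$, with $S_n\to-\infty$ and $T_n>0$. Suppose that both sequences satisfy \eqref{norad}, and that for some $\sigma>0$
\begin{equation}\label{close}
\|u_n(t)-\tilde u_n(t)\|_{H^1}\le Ke^{\sigma t}\qquad\text{for }S_n\le t\le0 .
\end{equation}
Then $u_n(0,x)-\tilde u_n(0,x)\to0$ for every $x\ge0$.
\end{proposition}

\begin{proof}
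The hypotheses are inherited by every halfline $[x,\infty)$, so we may take $x=0$. It is also enough to argue along subsequences. Lemma \ref{l:continuation} provides matrices $Z=(J,J^\#)$ and $\tilde Z=(\tilde J,\tilde J^\#)$. Set
$$\Omega_n=U_n(0,S_n)\,\tilde U_n(S_n,0),\qquad \Xi=\{\la:|\gamma(\la)|<\sigma/2\}.$$
The set $\Xi$ is a neighbourhood of both axes.

Fix $\la\in\Xi$, and divide $[S_n,0]$ by points $0=t_0>t_1>\dots$ into equal steps, of length between $\frac12\jl^{-2}$ and $\jl^{-2}$. Then
$$\Omega_n-I=\sum_kU_n(0,t_k)\big[U_n(t_k,t_{k+1})-\tilde U_n(t_k,t_{k+1})\big]\tilde U_n(t_{k+1},0).$$
Lemma \ref{l:short}, Lemma \ref{l:long}(b) with $\gamma_0=\sigma/2$, and \eqref{close} give
\begin{equation}\label{Obound}
\|\Omega_n\|\le1+Ce^{2|\la|^4}\sum_ke^{\sigma t_k/2}\le C\jl^2e^{2|\la|^4}.
\end{equation}
So a subsequence converges in $\Xi$ to a holomorphic matrix $\Omega$.

For $\la\in\Xi$ with $\re\la>0$, formula \eqref{evolution} gives
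$$\Omega_n\tilde J_n(0)-J_n(0)=e^{i\la^2S_n/2}U_n(0,S_n)\big(\tilde J_n(S_n)-J_n(S_n)\big).$$
The right-hand side is $O(e^{\sigma S_n/2})$, by Lemma \ref{l:jost}(a) and Lemma \ref{l:long}(b). Hence $\Omega\tilde J=J$ there. By symmetry, $\Omega\tilde J^\#=J^\#$ in $\Xi\cap\{\re\la<0\}$. The sets $\mathcal D_\pm\cap\Xi$ are connected, so on both of them
$$\Omega=Z\tilde Z^{-1}.$$
Since $\Xi\cup\mathcal D_+\cup\mathcal D_-=\mathbb C$, this formula extends $\Omega$ to an entire function.

This function has order at most four. In $\Xi$ this follows from \eqref{Obound}. Outside $\Xi$ we have $1/\rho\le C\jl$, and it follows from Lemma \ref{l:continuation}. Moreover, $\Omega$ is bounded on every ray not contained in an axis. The Phragm\'en--Lindel\"of principle, applied in sectors of opening less than $\pi/4$, shows that $\Omega$ is bounded. So it is constant.

Letting $\la\to+\infty$ in $\Omega\tilde J=J$, and $\la\to-\infty$ in $\Omega\tilde J^\#=J^\#$, we find $\Omega=I$. Thus $J=\tilde J$. By Lemma \ref{l:jost}(a), $\limsup_n|u_n(0,0)-\tilde u_n(0,0)|\le C\la^{-1/2}$ for every $\la\ge1$, which ends the proof.
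\end{proof}

\begin{remark}\label{approx}
Proposition \ref{rigidity} applies to the restrictions to a halfline of two $H^1$-bounded sequences of solutions of \eqref{nls}. Indeed, by point 1 of Section \ref{sec:setting}, the $n$-th solutions can be approximated on $[S_n,T_n]$ by solutions with data in $D(H)$, with an error below $e^{\sigma S_n}$.
\end{remark}

\noindent
{\em Proof of Theorem 3.} Suppose that the second alternative fails for every $v>0$. Since $\varphi$ is confined, we can choose $T_n\ge n$ and $S_n\le-n$ such that the norms of $u_e(s)$ and $\varphi_e(s)$ in $L^2(|s|/n,\infty)$ are below $1/n$, for $s=S_n$ and $s=T_n$. Fix $t_0\in\R$. The constant sequences $u_e(t_0+\cdot)$ and $\varphi_e(t_0+\cdot)$, on $[S_n-t_0,T_n-t_0]$, satisfy the hypotheses of Proposition \ref{rigidity} for large $n$, with $v_n=2/n$ and a suitable $K$. Hence $u_e(t_0)=\varphi_e(t_0)$. \qed

\section{Ejection from a standing wave}\label{sec:ejection}

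Let $\Phi$ be an admissible bound state. To apply Proposition \ref{rigidity}, we show that a solution starting very close to $\Or_\Phi$ leaves it exponentially, along the unstable modes. In this section $c$ and $C$ are positive constants depending only on the equation and on $\Phi$.

\begin{lemma}\label{l:modes}
There exist an integer $k\ge0$, numbers $\nu_1,\dots,\nu_k>0$ and real functions $f_i,g_i\perp\Phi$ such that
$$L_-g_i=f_i,\qquad L_+f_i+\nu_i^2g_i\in\R\Phi,\qquad \langle f_i,g_l\rangle=\delta_{il},$$
and $\langle L_+f,f\rangle\ge c\|f\|_{H^1}^2$ for every real $f$ orthogonal to $\Phi,g_1,\dots,g_k$. The functions $f_i$ are linearly independent on some compact subset $\mathcal K$ of the halflines.
\end{lemma}

\begin{proof}
On the space $X$ of real $H^1$ functions orthogonal to $\Phi$, consider the forms $q(f)=\langle L_+f,f\rangle$ and $q_0(f)=\langle L_-^{-1}f,f\rangle$. The form $q$ is the sum of a coercive form and a weakly continuous one, so it has a finite Morse index $k$. Since $\|f\|_{L^2}^2\le Cq_0(f)^{1/2}\|f\|_{H^1}$, the form $q$ is closed and bounded below in the completion of $X$ with respect to $q_0$.

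The negative spectrum of the associated selfadjoint operator therefore consists of $k$ eigenvalues $-\nu_i^2$, with $q_0$-orthonormal eigenfunctions $f_i$. Put $g_i=L_-^{-1}f_i$. On the $q_0$-orthogonal complement of the $f_i$ we have $q\ge0$. A null vector in this complement would lie in the kernel of $q$ on $X$, which is trivial by (A1). So $q$ is positive on the complement, and hence coercive.

Finally, suppose that a combination of the $f_i$ vanishes on the halflines. We have $L_-L_+f_i=-\nu_i^2f_i$. Applying the local operator $L_-L_+$ repeatedly, we see that the component $f$ of the combination belonging to any single value $\nu$ vanishes there too. Then (A2), applied to the pair $(f,-\nu^{-2}L_+f)$, gives $f=0$. Since the span of the $f_i$ is finite-dimensional, a compact subset of the halflines suffices.
\end{proof}

Near $\Or_\Phi$ we write
$$u=e^{i\theta}(\Phi+f+ig),\qquad f,g\text{ real},\qquad g\perp\Phi,$$
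where $\theta$ is the argument of $\int_\G u\Phi$. The quantity $d=\|f+ig\|_{H^1}$ is comparable to $\dist(u,\Or_\Phi)$. We set
$$\xi_i=\langle f,g_i\rangle,\qquad \eta_i=\langle g,f_i\rangle,\qquad f^\perp=f-\sum_i\xi_if_i,\qquad \nu=\operatorname{diag}(\nu_i),$$
and $\ve_u=|Q(u)-Q(\Phi)|+|E(u)-E(\Phi)|$.

\begin{lemma}\label{l:modulation}
There is $\delta_0>0$ such that, as long as a solution satisfies $d\le\delta_0$,
\begin{gather}
|\dot\theta-\omega|\le Cd,\qquad |\dot\xi-\eta|+|\dot\eta-\nu^2\xi|\le C(d^2+\ve_u),\label{ode}\\
|\eta|^2-|\nu\xi|^2+c\|f^\perp\|_{H^1}^2\le C(d^3+\ve_u),\qquad d^2\le C(|\xi|^2+\ve_u).\label{coercive}
\end{gather}
Suppose moreover that $d\le\delta\le\delta_0$ on $[t_1,t_0]$, with $d(t_1)\le\delta^3$ and $d(t_0)=\delta$. Then, at time $t_0$,
\begin{equation}\label{exit}
|\xi|\ge c\delta,\qquad |\eta-\nu\xi|\le C\delta^2,\qquad \|f^\perp\|_{H^1}\le C\delta^{3/2}.
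\end{equation}
\end{lemma}

\begin{proof}
With errors measured in $L^2$, equation \eqref{nls} reads
$$f_t=L_-g+(\dot\theta-\omega)g+O(d^2),\qquad g_t=-L_+f-(\dot\theta-\omega)(\Phi+f)+O(d^2).$$
Pairing the second equation with $\Phi$ gives the bound on $\dot\theta$. Expanding the mass gives $|\langle f,\Phi\rangle|\le C(d^2+\ve_u)$. Pairing the two equations with $g_i$ and $f_i$ then completes \eqref{ode}.

Since $\Phi$ is a critical point of $E+\omega Q$, we have
$$\langle L_+f,f\rangle+\langle L_-g,g\rangle\le C(d^3+\ve_u).$$
By Lemma \ref{l:modes} and the bound on $\langle f,\Phi\rangle$,
$$\langle L_+f,f\rangle\ge-|\nu\xi|^2+c\|f^\perp\|^2_{H^1}-C(d^3+\ve_u).$$
Also, $\langle L_-g,g\rangle\ge|\eta|^2+c\|g-\sum_i\eta_ig_i\|_{H^1}^2$. For $\delta_0$ small, \eqref{coercive} follows.

In the last statement we have $\ve_u\le C\delta^3$, so $|\xi(t_0)|\ge c\delta$ by \eqref{coercive}. The vector $z=\eta-\nu\xi$ solves $\dot z=-\nu z+O(\delta^2)$, with $|z(t_1)|\le C\delta^3$. Hence $|z(t_0)|\le C\delta^2$. It follows that $|\nu\xi|^2-|\eta|^2\le C\delta^3$ at $t_0$, and \eqref{coercive} bounds $f^\perp$.
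\end{proof}

\noindent
{\em Proof of Theorem 1.} It suffices to prove \eqref{radiation} for small $\delta$, taking for $t_2$ the first time after $t_1$ at which $d=\delta$. If the claim fails, then after a translation in time there are solutions $u_n$ and times $\tau_n<0$, $T_n\ge n$ such that
$$d_n(\tau_n)\to0,\qquad d_n\le\delta\ \text{ on }[\tau_n,0],\qquad d_n(0)=\delta,\qquad Q_{T_n/n}(u_n(T_n))\to0 .$$
Then $\ve_n:=\ve_{u_n}\to0$, and the solutions are uniformly bounded in $H^1$. By continuity of the flow, $\tau_n\to-\infty$. Below, $o(1)$ is uniform in time as $n\to\infty$.

Consider $\Lambda_n=\xi_n\cdot\eta_n$ on $[\tau_n,0]$. By \eqref{ode} and \eqref{coercive}, for $\delta$ small,
\begin{equation}\label{lyapunov}
\dot\Lambda_n\ge c\,d_n^2-C\ve_n\ge2\sigma|\Lambda_n|-C\ve_n ,
\end{equation}
where $\sigma>0$ depends only on $\Phi$. Since $\Lambda_n(\tau_n)\to0$, integrating forward gives $\Lambda_n\ge-o(1)$. Integrating backward from $t=0$ gives $\Lambda_n(t)\le Ce^{2\sigma t}+o(1)$. The first inequality in \eqref{lyapunov} then yields
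$$\int_{t-1}^td_n^2\le Ce^{2\sigma t}+o(1)\qquad\text{for }\tau_n+1\le t\le0 .$$
Since $|\xi_n|+|\dot\xi_n|\le Cd_n+o(1)$, it follows that $|\xi_n(t)|\le Ce^{\sigma t}+o(1)$. By \eqref{coercive}, the same bound holds for $d_n(t)$.

Choose $S_n\to-\infty$ so slowly that $S_n\ge\tau_n+1$ and $d_n(t)\le Ce^{\sigma t}$ on $[S_n,0]$. Set
$$\tilde u_n(t)=e^{i\theta_n(S_n)+i\omega(t-S_n)}\Phi .$$
The bound on $\dot\theta$ in \eqref{ode} gives \eqref{close}. Both sequences satisfy \eqref{norad} on every halfline, with $v_n=\max\{n^{-1/2},|S_n|^{-1/2}\}$. By Proposition \ref{rigidity} and Remark \ref{approx}, $|u_n(0)|\to\Phi$ pointwise on the halflines. By equicontinuity, the convergence is uniform on the set $\mathcal K$ of Lemma \ref{l:modes}.

Denote by $f^{(n)}$ and $g^{(n)}$ the functions $f$ and $g$ associated with $u_n(0)$. We have
$$|u_n(0)|^2-\Phi^2=2\Phi f^{(n)}+|f^{(n)}+ig^{(n)}|^2,$$
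and $\Phi$ is bounded below on $\mathcal K$. Hence $\max_{\mathcal K}|f^{(n)}|\le C\delta^2+o(1)$. On the other hand, \eqref{exit} and the linear independence of the $f_i$ on $\mathcal K$ give $\max_{\mathcal K}|f^{(n)}|\ge c\delta-C\delta^{3/2}$ for large $n$. For small $\delta$ this is a contradiction, so \eqref{radiation} holds.

To prove the one-pass property, choose $T'\ge T$ such that $Q_{vT'}(\Phi^+)<m/4$. By continuity of the flow there is $\ve'\le\ve$, with $\ve'<\delta$, such that $\dist(u(t_3),\Or_{\Phi^+})\le\ve'$ implies $Q_{vT'}(u(t_3+T'))<m$. If $\dist(u(t_2),\Or_\Phi)\ge\delta$ for some $t_2\in[t_1,t_3]$, this contradicts \eqref{radiation} at $t=t_3+T'$. \qed

\section{The potential well of the symmetric state}\label{sec:well}

We now work on the star graph, with $N\ge3$, $\alpha>0$, $M>2\beta$ and the notation \eqref{constants}. Note that $\kappa>\beta$. The sets $\mathcal W$ and $\mathcal X$ are separated by the \emph{wall}
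$$\Gamma=\{u\in H^1_M:\max_jm_j(u)=m_*\}.$$

In \cite{acfn-local} the energy is lowered by replacing the function on each edge with a piece of soliton, using \cite[Theorem 4.1]{ast}. In the cubic case this reduction becomes explicit through a Bogomolny-type completion of the square. Let $\psi\in H^1(\R^+)$ have mass $m$, let $\mu(x)=\int_x^\infty|\psi|^2$, and for $h\in\R$ set $D_h\psi=\psi'-(\mu-h)\psi$. Integrating by parts and using $\mu'=-|\psi|^2$, one finds
\begin{gather}
\int_0^\infty\big(|\psi'|^2-|\psi|^4\big)=\|D_h\psi\|_{L^2}^2-(m-h)|\psi(0)|^2-\frac{(m-h)^3+h^3}3,\label{square}\\
|\psi(0)|^2=h^2-(m-h)^2-2\re\int_0^\infty\bar\psi\,D_h\psi .\label{trace}
\end{gather}

\begin{lemma}\label{l:wall}
(a) One has $E\ge E_*$ on $\Gamma$. If $u_n\in\Gamma$ and $E(u_n)\to E_*$, then $\dist(u_n,\mathcal S)\to0$.

\noindent
(b) There are $\ve_0,a_0>0$ such that $|u(\vv)|\ge a_0$ whenever $u\in\mathcal W$ and $E(u)\le E_*+\ve_0$.
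\end{lemma}

\begin{proof}
(a) Let $r_j=m_j(u)-\kappa$, so that $\sum_jr_j=-\alpha$. Add the identities \eqref{square}, with $h=\kappa$, over the edges. The terms at the vertex cancel, and
$$E(u)=\sum_j\|D_\kappa u_j\|_{L^2}^2-\frac13\sum_jr_j^3-\frac{N\kappa^3}3 .$$
On $\Gamma$ we may assume $r_1=\beta$. Then $r_j\le\beta$ for all $j$, and $\sum_{j\ge2}(r_j+\beta)=0$. From the identity $r^3=(r+\beta)^2(r-2\beta)+3\beta^2(r+\beta)-\beta^3$ we obtain
$$E(u)-E_*=\sum_j\|D_\kappa u_j\|_{L^2}^2+\frac13\sum_{j\ge2}(r_j+\beta)^2(2\beta-r_j)\ge0 .$$

Now let $u_n\in\Gamma$, with $r_1=\beta$ and $E(u_n)\to E_*$. Then $D_\kappa u_{n,j}\to0$ in $L^2$, and $r_j\to-\beta$ for $j\ge2$. By \eqref{trace}, $|u_n(\vv)|^2\to\kappa^2-\beta^2$. So any weak limit $u$ solves, on each edge, the system
$$u_j'=(\mu_j-\kappa)u_j,\qquad \mu_j'=-|u_j|^2,$$
with $|u_j(0)|^2=\kappa^2-\beta^2$, $\mu_1(0)=\kappa+\beta$, and $\mu_j(0)=\kappa-\beta$ for $j\ge2$. By uniqueness for this system, $u\in\mathcal S$. Thus no mass is lost and the convergence is strong in $L^2$. Since the energies converge, it is also strong in $H^1$.

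(b) Use \eqref{square} with $h=m_j/2$ on the $j$-th edge. For $u\in\mathcal W$ this gives
$$E(u)\ge-\frac1{12}\sum_jm_j^3-\Big(\frac M2+\alpha\Big)|u(\vv)|^2\ge-\frac{m_*^2M}{12}-\Big(\frac M2+\alpha\Big)|u(\vv)|^2 .$$
The claim follows because
$$-12E_*-m_*^2M=(\kappa-\beta)\big(3N\kappa^2+2(N-1)\kappa\beta+3(N-2)\beta^2\big)>0 .\qedhere$$
\end{proof}

\noindent
{\em Proof of Theorem 2.} Item 1 follows from Lemma \ref{l:wall}(a), since a solution cannot pass between $\mathcal W$ and $\mathcal X$ without meeting $\Gamma$.

For item 2, let $I$ be the convex hull of the closed set $\{t:u(t)\in\Gamma\}$. If $\ve$ is small, Lemma \ref{l:wall}(a) shows that $u(t)$ is as close to $\mathcal S$ as we wish whenever it lies on $\Gamma$. The one-pass property, applied to the finitely many pairs of circles in $\mathcal S$, gives $\dist(u(t),\mathcal S)\le\delta$ on all of $I$. Outside $I$ the solution does not meet $\Gamma$. The bound at the vertex is Lemma \ref{l:wall}(b).

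For item 3, let $\Phi\in\mathcal S$ be positive, with its bump on the first edge. By point 3 of Section \ref{sec:setting}, we have $k=1$ in Lemma \ref{l:modes}, so $\xi$, $\eta$ and $\nu$ are scalars. Let $\ell$ be the integral of $\Phi f_1$ over the first edge. We claim that $\ell\ne0$. Otherwise, corrections of order $\tau^2$ supported in the first two edges would turn $\Phi+\tau f_1$ into an element of $\Gamma$. Its energy would be $E_*-\nu^2\tau^2+o(\tau^2)$, contradicting Lemma \ref{l:wall}(a). Changing the sign of $f_1$ and $g_1$ if necessary, we assume $\ell<0$.

Fix a small $\delta>0$. For $\tau>0$ much smaller than $\delta^3$, let $u$ be the solution with datum
$$u(0)=\sqrt M\,\frac{\Phi+i\tau g_1}{\|\Phi+i\tau g_1\|_{L^2}} .$$
Then $\xi(0)=0$, $\eta(0)\ge\tau/2$, $d(0)\le C\tau$ and $\ve_u\le C\tau^2$. Put $z_\pm=\eta\pm\nu\xi$, and consider the region
$$z_+\ge\max\{|z_-|,\tau/2\},$$
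which contains the datum. In this region $d\le Cz_+$ by \eqref{coercive}. So, as long as $d\le\delta$, \eqref{ode} gives
$$|\dot z_\pm\mp\nu z_\pm|\le C\delta z_+\le\nu z_+/4 .$$
The region is therefore forward invariant, and $z_+$ grows exponentially. Hence there is a first time $t_+>0$ at which $d=\delta$. At that time $z_+>0$, and \eqref{exit} gives $\xi\ge c\delta$ and
$$m_1(u(t_+))-m_*=2\ell\xi+O(\delta^{3/2})<0 .$$
The other masses are close to $\kappa-\beta<m_*$, so $u(t_+)\in\mathcal W$.

The solution $\overline{u(-t)}$ has the same datum with $\tau$ replaced by $-\tau$. The same argument, with the signs of $z_\pm$ reversed, gives a time $t_-<0$ at which $d=\delta$ and $\xi\le-c\delta$. So $u(t_-)\in\mathcal X$.

At the times $t_\pm$ the distance from $\mathcal S$ is larger than some $\delta'>0$ that depends on $\delta$ but not on $\tau$. Let $\ve'$ be given by the one-pass property for $\delta'$, for all pairs of circles in $\mathcal S$. Choose $\ve''\le\ve$ so small that every point of $\Gamma$ with energy below $E_*+\ve''$ is within $\ve'$ of $\mathcal S$. For $\tau$ small we then have
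\begin{gather*}
\dist(u(0),\mathcal S)<\ve',\qquad E(u)<E_*+\ve'',\qquad \dist(u(t_\pm),\mathcal S)>\delta',\\
u(t_-)\in\mathcal X,\qquad u(t_+)\in\mathcal W .
\end{gather*}
These conditions define an open set of data in $H^1_M$. If a solution from this set met $\Gamma$ at a time $t\ge t_+$, it would violate the one-pass property on $[0,t]$. If it met $\Gamma$ at a time $t\le t_-$, it would violate it on $[t,0]$. Hence it lies in $\mathcal X$ for all $t\le t_-$ and in $\mathcal W$ for all $t\ge t_+$. \qed

\end{document}
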